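\documentclass[a4paper,10pt,leqno]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\Ad}{\mathbb A}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\hh}{\mathfrak h}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}

\newtheorem{defin}{Definition}[section]
\newtheorem{thm}[defin]{Theorem}
\newtheorem{lemma}[defin]{Lemma}
\newtheorem{cor}[defin]{Corollary}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{ex}[defin]{Example}
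\newtheorem*{conv}{Convention}
\newtheorem*{gthm}{Good Reduction Theorem}
\newtheorem*{quest}{Question}

\begin{document}

\begin{center}
{\LARGE\bf On good reduction of local systems of geometric origin and pure motives}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that a local system of geometric origin on a smooth complex curve is, in a Zariski neighbourhood of any point, a direct summand of the cohomology of a smooth projective family. From this we deduce the criterion of N\'eron, Ogg and Shafarevich for all pure motives over function fields of characteristic zero: an unramified motive is cut out of a variety with good reduction. In particular, the motives of even-dimensional Lefschetz degenerations have potentially good reduction, although the varieties themselves need not.
\end{abstract}

\section{Introduction}

Local systems \textit{of geometric origin} record how the cohomology of a smooth projective variety moves in a family. If the family extends smoothly over a point of the base, its local monodromy at this point is trivial. The criterion of N\'eron, Ogg and Shafarevich states that the converse holds for abelian varieties, see \cite{ST}. Up to base change and birational modifications, it also holds for complex K3 surfaces, by Kulikov \cite{Kul} and Persson and Pinkham \cite{PP}, and for hyper-K\"ahler manifolds, by Koll\'ar, Laza, Sacc\`a and Voisin \cite{KLSV}. For general varieties it is false. The simplest examples are curves degenerating to a reducible curve of compact type. Further degenerations with finite monodromy and no smooth filling were found by Friedman \cite{Fri} for quintic surfaces, by Voisin \cite{Voi} for fourfolds acquiring a node and by Cynk and van Straten \cite{CvS} for Calabi-Yau threefolds.

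For curves the defect disappears on passing to the Jacobian. This suggests that in general one should keep the cohomology and be prepared to change the variety. In higher weight, however, no substitute for the Jacobian is available.

To be precise, a semisimple local system $V$ on a smooth complex variety $X$ is said to be of geometric origin if there are a dense open subset $U\subset X$ and a smooth projective morphism $f\colon Y\to U$ such that $V|_U$ is a direct summand of $\bigoplus_iR^if_*\CC$. The definition gives no control over $U$. Langer and Simpson raise in \cite[Section 2.5]{LS} the problem of realizing $V$ by a family which is smooth wherever $V$ is defined. They point out that it is unclear what to expect even for a Lefschetz pencil of even-dimensional varieties, pulled back to a double cover which kills the local monodromy. The local form of the problem asks whether $U$ can be made to contain a given point. In terms of motives, it asks whether a motive with unramified realization is cut out of a variety with good reduction. A motivic version of the criterion has also been asked for in \cite{MO}.

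We solve the local problem over curves in characteristic zero, with no restriction on the rank, the weight or the type of degeneration.

\begin{gthm}[cf. Theorems \ref{main} and \ref{NOS}]\
\begin{enumerate}
\item[(i)] Let $V$ be a local system of geometric origin on a smooth complex curve $X$ and let $\Sigma\subset X$ be finite. Then $V$ is a direct summand of the cohomology of a smooth projective family over a Zariski neighbourhood of $\Sigma$.
\item[(ii)] Let $K$ be a function field in one variable over a field of characteristic zero. A pure motive over $K$, in the sense of Andr\'e, is unramified at a place $v$ if and only if it is, up to Tate twist, a direct summand of the motive of a smooth projective variety with good reduction at $v$.
\end{enumerate}
\end{gthm}

As far as we know, this was previously available only for special motives, such as those built from the classes of varieties mentioned in the positive results above.

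We do not try to improve the singular fibres of the given family $Y$. Instead, we write $V$ as an integral transform. If $V$ has rank $n$, we use $Y$ to build one fixed variety $B$ over a homogeneous space $\cM$ of vector bundles. The Hecke modifications at a point $x$ give a map $\PP^{n-1}\to\cM$, and we show that $V$ occurs in the cohomology of the fibre products $\PP^{n-1}\times_{\cM}B$ as $x$ varies. The singular fibres of $Y$ now only affect $B$, which does not depend on $x$ and can be resolved once and for all. A general translate of $\PP^{n-1}$ is then transversal to it at any prescribed value of $x$.

That $V$ does occur is proved modulo a prime, using L.~Lafforgue's theorem \cite{Laf} and the averaging operator of Frenkel, Gaitsgory and Vilonen \cite{FGV}, which is built from a sheaf of Laumon \cite{Lau1}. In \cite[Section 10]{FGV}, Lafforgue's theorem is used to show that this operator vanishes on bundles of rank less than $n$. We apply the same reasoning in rank $n$, where it yields a projector, in the spirit of Beilinson's spectral projector. Obtaining geometric local systems as Hecke eigenvalues is a method of Heinloth, Ng\^o and Yun \cite{HNY}, which F{\ae}rgeman \cite{Fae} applies to arbitrary rigid local systems on curves.

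The tools concerning specialization and automorphic forms are collected in section two. In section three we construct the integral transform and prove the first part of the theorem. The second part is derived from it in section four. Section five contains consequences for degenerations with finite monodromy, one of them over number fields. An elementary statement on character sums is proved in the appendix.

Our families are smooth at the prescribed points but may acquire singular fibres elsewhere. Thus every curve is covered by two open subsets over which $V$ is realized smoothly, but we do not settle the global form of the problem of \cite{LS}, which for curves is the following

\begin{quest}
Is every local system of geometric origin on a smooth curve $X$ a direct summand of the cohomology of a single smooth projective family over all of $X$?
\end{quest}

\section{Geometric origin and the Langlands correspondence}

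\subsection{Geometric origin}

We fix a prime $\ell$ and an isomorphism $\Ql\cong\CC$. Over $\CC$ we pass freely between $\ell$-adic and Betti cohomology. Varieties are separated and of finite type, but need not be connected or equidimensional. Base curves are connected.

\begin{defin}
Let $X$ be a smooth curve over an algebraically closed field in which $\ell\neq0$.
\begin{enumerate}
\item[(i)] An irreducible local system $V$ on $X$ \textbf{occurs} in a constructible complex $\cK$ on $X$ if, on some dense open subset, it is a subquotient of a lisse cohomology sheaf of $\cK$. It occurs in a variety $f\colon Z\to X$ if it occurs in $Rf_!\Ql$.
\item[(ii)] Over $\CC$, a semisimple local system $V$ on $X$ has \textbf{good reduction} along a finite set $\Sigma\subset X$ if there are a dense open subset $U\supset\Sigma$ and a smooth projective morphism $f\colon Y\to U$ such that $V|_U$ is a direct summand of $\bigoplus_iR^if_*\CC$.
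\end{enumerate}
\end{defin}

For $f$ smooth and projective, the local systems $R^if_*\Ql$ are geometrically semisimple and $Rf_*\Ql$ is the direct sum of their shifts, see \cite{De1,De2,De3}. Since we may take disjoint unions, it suffices in (ii) that each irreducible summand of $V$ occurs in such a family.

\begin{lemma}\label{spec}
\begin{enumerate}
\item[(i)] Let $C$ be a smooth projective complex curve, $S$ a smooth connected complex variety and $\Omega\subset C\times S$ the complement of a divisor which is finite \'etale over $S$. Let $V$ and $W$ be local systems on $\Omega$. If $V$ is a subquotient of $W$ on one fibre of $\Omega\to S$, then this holds on every fibre.
\item[(ii)] Let $\Lambda$ be the ring of Witt vectors of $\overline\FF_p$, $p\ne\ell$, with an embedding into $\CC$. Let $\Omega\subset\PP^1_\Lambda$ be the complement of a divisor which is finite \'etale over $\Lambda$. Then the restrictions of lisse $\Ql$-sheaves from $\Omega$ to $\Omega_\CC$ and to $\Omega_{\overline\FF_p}$ are fully faithful and preserve irreducibility. The restrictions to $\Omega_{\overline\FF_p}$ are tame.
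\end{enumerate}
\end{lemma}

\begin{proof}
In (i) the map $\Omega\to S$ is a locally trivial fibration. In (ii) the fundamental groups of both fibres surject onto $\pi_1(\Omega)$, and by Abhyankar's lemma all covers of $\Omega$ are tame, see \cite[Exp. XIII]{SGA1}.
\end{proof}

\subsection{Basic properties of the Langlands correspondence}

Let $k=\FF_q$ have characteristic different from $\ell$, let $F=k(z)$ and let $\Ad\supset\widehat\cO$ be the rings of adeles and integral adeles of $F$. We write $t_{\cK}$ for the Frobenius trace function of a complex $\cK$. Let $D\subset\PP^1(k)\setminus\{\infty\}$ have at least two elements and put
\[X=\PP^1\setminus D,\qquad G=\GL_n^D,\qquad K_D=\ker\big(\GL_n(\widehat\cO)\to G(k)\big).\]
A \textit{level structure} on a vector bundle $E$ of rank $n$ on $\PP^1$ is an isomorphism $\tau\colon E|_D\to\cO_D^n$. If $a$ denotes a uniformizer at $\infty$, viewed as a central element, then
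\[\cB=\GL_n(F)\backslash\GL_n(\Ad)/K_Da^{\ZZ}\]
is the set of isomorphism classes of pairs $(E,\tau)$ up to twists by $\cO(\infty)$. We identify $L^2(\cB)$ with the space of $K_D$-invariants in $L^2(\GL_n(F)\backslash\GL_n(\Ad)/a^\ZZ)$. A subsheaf $E'\subset E$ which agrees with $E$ near $D$ inherits the level structure. For $x\in X(k)$ we have the Hecke operator
\[(T_x\varphi)(E,\tau)=\sum_{E'\subset E,\ E/E'\cong k(x)}\varphi(E',\tau).\]

\begin{thm}[Lafforgue]\label{Laf}
There is a bijection $\pi\mapsto V_\pi$ between cuspidal automorphic representations of $\GL_n(\Ad)$ and irreducible lisse Weil sheaves of rank $n$ on sufficiently small open subsets of $\PP^1_k$. It is compatible with twists by characters $\alpha^{\deg}$ and has the following properties.
\begin{enumerate}
\item[(i)] We have $\pi^{K_D}\neq0$ if and only if $V_\pi$ is lisse on $X$ and tame along $D$.
\item[(ii)] In this case the Satake parameters of $\pi$ at the closed points of $X$ are the Frobenius eigenvalues of $V_\pi$. In particular, $T_x$ acts on $\pi^{K_D}$ by $q^{(n-1)/2}t_{V_\pi}(x)$, and $a$ acts trivially if and only if $\det(\Fr_\infty,V_\pi)=1$.
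\item[(iii)] If $\det V_\pi$ has finite order, then $V_\pi$ is an \'etale sheaf and is pure of weight zero.
\end{enumerate}
\end{thm}

\begin{proof}
See \cite[VI.9, VII.5 and VII.6]{Laf} and, for Weil sheaves, \cite[1.3]{De3}. For (i) one uses in addition that the local correspondence preserves depth zero, see \cite{ABPS}.
\end{proof}

\subsection{The averaging operator}

Let $U\subset X$ be the complement of $N$ rational points of $\PP^1$ and let $W$ be a lisse sheaf on $U$. A torsion sheaf of length $d$ on $U$, together with a complete flag of subsheaves, determines points $y_1,\dots,y_d\in U$, the supports of the graded pieces. The direct image of $\bigotimes_jy_j^*W$ under the map forgetting the flag is the \textit{Springer complex} of $W$ on the stack of torsion sheaves of length $d$. It carries an action of the symmetric group $S_d$, which extends the permutation action over the sheaves supported at $d$ distinct points, see \cite[Section 3]{Lau1}.

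\begin{defin}
\textbf{Laumon's sheaf} $\cL_W$ is the direct summand of $S_d$-invariants in the Springer complex, taken without shift or twist. The \textbf{averaging operator} is
\[(\Av_W^d\varphi)(E,\tau)=\sum_{E'}t_{\cL_W}(E/E')\,\varphi(E',\tau),\]
where $E'$ runs through the subsheaves of $E$ such that $E/E'$ has length $d$ and is supported in $U$.
\end{defin}

\begin{prop}\label{eigen}
The operator $\Av^d_W$ lies in the tensor product of the spherical Hecke algebras at the closed points of $U$. On an eigenvector whose Satake parameters are the Frobenius eigenvalues of a lisse Weil sheaf $V'$, it acts by $q^{d(n-1)/2}$ times the coefficient of $u^d$ in
\[L(U,W\otimes V',u)=\prod_{v\in|U|}\det\big(1-u^{\deg v}\Fr_v,W\otimes V'\big)^{-1}.\]
\end{prop}

\begin{proof}
The function $t_{\cL_W}$ is a product of local factors. By \cite[3.3.8]{Lau1}, the factor at $v$ has Satake transform $\sum_\mu q_v^{|\mu|(n-1)/2}s_\mu(\Fr_v,W)\,s_\mu$, where $q_v=q^{\deg v}$ and $s_\mu$ is the Schur polynomial of the partition $\mu$. Now apply Cauchy's identity, cf. \cite[Section 10]{FGV}.
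\end{proof}

For the rest of this section, let $V$ be a tame, geometrically irreducible, lisse Weil sheaf of rank $n$ on $X$ with $\det(\Fr_\infty,V)=1$. Then $\det V$ has finite order by \cite[1.3.4]{De3}. Let $\pi$ correspond to $V$ and let $\Pi$ be the orthogonal projection of $L^2(\cB)$ onto
\[\sum_{\zeta^n=1}(\pi\otimes\zeta^{\deg})^{K_D}.\]

\begin{prop}\label{proj}
Assume that $d>n^2(N-2)$ and that $n$ divides $d+1$. Then there is a constant $c\neq0$ such that
\[T_x\circ\Av^d_{V^\vee}=c\,t_V(x)\,\Pi\qquad\text{for all }x\in X(k).\]
\end{prop}

\begin{proof}
By the spectral decomposition \cite[Chapters V and VI]{MW}, the space $L^2(\cB)$ is a direct integral of spaces $\rho^{K_D}$. Here $\rho$ is a subquotient of a representation induced from a cuspidal representation $\rho_1\otimes\dots\otimes\rho_r$ of a Levi subgroup, not necessarily unitary, and $r=1$ only on the cuspidal part. If $\rho^{K_D}\ne0$, the Iwasawa decomposition shows that each $\rho_i$ has invariants under the corresponding group of level $D$. By Theorem \ref{Laf}, the Satake parameters of $\rho$ are those of the tame lisse sheaf $V'=\bigoplus V_{\rho_i}$ of rank $n$ on $X$.

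The sheaf $V^\vee\otimes V'$ has Euler characteristic $n^2(2-N)$ on $U_{\bar k}$, and its $H^0_c$ vanishes. If its $H^2_c$ vanishes too, then its $L$-function is a polynomial of degree $n^2(N-2)<d$. In this case $\Av^d_{V^\vee}$ is zero on $\rho^{K_D}$ by Proposition \ref{eigen}.

Otherwise there is a non zero map $V'\to V$ over $\bar k$. It is an isomorphism, as $V$ is geometrically irreducible and the ranks agree. Hence $r=1$, $V'=V\otimes\zeta^{\deg}$ and $\rho=\pi\otimes\zeta^{\deg}$. Since $a$ acts trivially, we have $\zeta^n=1$. Now
\[L(U,V^\vee\otimes V',u)=\frac{P(\zeta u)}{1-q\zeta u},\qquad P(u)=\det\big(1-u\Fr,H^1_c(U_{\bar k},V^\vee\otimes V)\big).\]
As $\deg P=n^2(N-2)+1\le d$, the coefficient of $u^d$ is $(q\zeta)^dP(1/q)$. The weights of $H^1_c$ are at most one by \cite[3.3.1]{De3}, so $P(1/q)\neq0$. The operator $T_x$ acts by $q^{(n-1)/2}\zeta\,t_V(x)$. Since $\zeta^{d+1}=1$, the claim holds with $c=q^{d+(d+1)(n-1)/2}P(1/q)$.
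\end{proof}

For $g\in G(k)$ let $\delta_g$ be the characteristic function of the point $(\cO^n,g)$ of $\cB$. We need $\Pi$ to be non zero on these functions. This can be achieved by a level which does not depend on $k$. The first half of the following proof is Harder's argument for the support of cusp forms \cite{Har}.

\begin{lemma}\label{support}
Assume that $D$ is the disjoint union of a set $D_0$ with $|D_0|\ge2$ and of points $v_1,\dots,v_e$, where $e=(n-1)(|D_0|-2)$. Assume further that $V$ is lisse on $\PP^1\setminus D_0$. Then $(\Pi\delta_g)(\cO^n,g)\neq0$ for all $g\in G(k)$.
\end{lemma}

\begin{proof}
Choose $0\ne\varphi\in\pi^{K_{D_0}}$. Vector bundles on $\PP^1$ split, so $\varphi(t\kappa)\neq0$ for a diagonal $t\in\GL_n(\Ad)$ and an element $\kappa\in\GL_n(\widehat\cO)$ which is trivial outside $D_0$. Let $E=\bigoplus\cO(e_i)$ be the bundle with lattice $t\widehat\cO^n$. After permuting the summands and twisting, we have $e_1\ge\dots\ge e_n=0$.

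Suppose that $e_i-e_{i+1}\ge|D_0|-1$ for some $i$. Write $E=E'\oplus E''$, where $E'$ consists of the first $i$ summands, and let $R$ be the unipotent radical of the parabolic subgroup preserving the generic fibre of $E'$. Since $H^1(\PP^1,E''^\vee\otimes E'(-D_0))=0$, we have
\[R(\Ad)=R(F)\cdot\big(R(\Ad)\cap tK_{D_0}t^{-1}\big).\]
As $\kappa$ normalizes $K_{D_0}$, it follows that $\varphi(ut\kappa)=\varphi(t\kappa)$ for all $u\in R(\Ad)$. This contradicts cuspidality. Hence $0\le e_i\le e$ for all $i$.

Let $b$ be the diagonal element whose $i$-th entry is a uniformizer at $v_1,\dots,v_{e_i}$ and $1$ elsewhere. At each place its entries have valuation $0$ or $1$, so $bK_Db^{-1}\subset K_{D_0}$. Thus $\varphi'(\,\cdot\,)=\varphi(\,\cdot\,b^{-1})$ lies in $\pi^{K_D}$. It is non zero at $t\kappa b$, and the bundle belonging to this element is $\bigoplus\cO(e_i)(-v_1-\dots-v_{e_i})\cong\cO^n$.

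The group $G(k)=\GL_n(\widehat\cO)/K_D$ preserves $\pi^{K_D}$ and permutes the level structures on $\cO^n$ transitively. So no $\delta_g$ is orthogonal to $\pi^{K_D}$. Finally, $(\Pi\delta_g)(\cO^n,g)$ is a positive multiple of $\langle\Pi\delta_g,\delta_g\rangle=\|\Pi\delta_g\|^2$.
\end{proof}

\section{Good reduction of local systems of geometric origin}

Here we prove the first part of the Good Reduction Theorem.

\begin{thm}\label{main}
A local system of geometric origin on a smooth complex curve $X$ has good reduction along every finite subset $\Sigma\subset X$.
\end{thm}

The argument is organized as follows.

\medskip
STEP one: We reduce to an irreducible local system $V$ on an open subset of $\PP^1$ and a single point $x_0$.

STEP two: We define varieties $Z_s\to X$, depending on a parameter $s=(g,h)$. They are not proper, and we make no claim about their smoothness.

STEP three: We show that $V$ occurs in $Z_s$ for general $s$, first over a finite field and then over $\CC$.

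STEP four: We show that for fixed $h$ and general $g$, every local system occurring in $Z_{(g,h)}$ has good reduction at $x_0$.

\subsection{Reduction to the projective line}\label{setup}

Let $\overline X$ be the smooth compactification of $X$. Adding sufficiently many points of $X$ to $\Sigma$, we get a reduced very ample divisor. It is the fibre over $0$ of a finite map $\phi\colon\overline X\to\PP^1$. Over a neighbourhood of $0$ this map is \'etale and its source is contained in $X$. There $\phi_*V$ is a local system of geometric origin, as one sees by composing a family for $V$ with $\phi$ over a smaller open set. Moreover, $V$ is a direct summand of $\phi^*\phi_*V$. So it suffices to show that each irreducible summand of $\phi_*V$ has good reduction at $0$.

Since we may shrink the curve around the given point and change the coordinate, we can adopt the following

\begin{conv}
The local system $V$ is irreducible of rank $n$ on $\PP^1\setminus D_0$, where $|D_0|\ge2$, and $\Sigma=\{x_0\}$. The set $D$ is obtained from $D_0$ by adding $(n-1)(|D_0|-2)$ points different from $x_0$. We put $X=\PP^1\setminus D$ and $G=\GL_n^D$. The local system $V$ occurs in a smooth projective family $f\colon Y\to U$, where $\infty\in U\subset X$. We put $N=|\PP^1\setminus U|$ and fix an integer $m$ such that
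\[d:=nm-1>n^2(N-2).\]
\end{conv}

By Poincar\'e duality, $V^\vee$ occurs in $Y$ as well.

\subsection{The auxiliary family}

Let $\cP$ be the affine space of polynomials of degree at most three in the $n^2|D|$ matrix entries on $G$, and put $S=G\times\cP$.

\begin{defin}\label{defZ}
Let $Z\to X\times S$ be the scheme whose fibre over $(x,g,h)$ parametrizes the following data.
\begin{enumerate}
\item[(i)] A chain of vector bundles $\cO^n=E_0\supset E_1\supset\dots\supset E_{d+1}$ on $\PP^1$ with quotients of length one, such that $E_0/E_1$ is supported at $x$ and $E_j/E_{j+1}$ is supported at a point $y_j\in U$ for $1\le j\le d$.
\item[(ii)] Points $\eta_1,\dots,\eta_d\in Y$ with $f(\eta_j)=y_j$.
\item[(iii)] An isomorphism $\gamma\colon\cO(-m\cdot\infty)^n\to E_{d+1}$.
\item[(iv)] An element $w\neq0$ with $w^2=h(g\cdot\gamma|_D)$.
\end{enumerate}
For $s\in S$ we write $Z_s\to X$ for the fibre over $s$.
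\end{defin}

The source and the target of $\gamma$ agree with $\cO^n$ near $D$, so $\gamma|_D$ is an element of $G$. The chains in (i) are parametrized by an iterated projective bundle over $X\times U^d$, and the isomorphisms in (iii) form an affine scheme of finite type over it. Hence $Z$ is separated and of finite type. The definition makes sense over any ring over which $D$, $U$ and $Y$ are given.

\subsection{The finite field case}

In this subsection we suppose that data $D_0,D,U,Y,n,m$ as in the convention are given over a finite field $k_0$ of characteristic $p\ne2,\ell$. We suppose that the points of $\PP^1\setminus U$ are rational and that $V$ is an irreducible tame lisse sheaf of rank $n$ on $(\PP^1\setminus D_0)_{\bar k_0}$ which occurs in $Y$.

\begin{prop}\label{finite}
Every non empty open subset $S^\circ\subset S_{k_0}$ contains a point $s\in S^\circ(\bar k_0)$ such that $V$ occurs in $Z_s$.
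\end{prop}

\begin{proof}
Frobenius permutes the finitely many irreducible sheaves occurring in $Y$. After enlarging $k_0$, we can therefore give $V$ the structure of a Weil sheaf, which we normalize by $\det(\Fr_\infty,V)=1$. Proposition \ref{proj} and Lemma \ref{support} then apply over every finite extension $k$ of $k_0$.

Let $s=(g,h)\in S(k)$. Let $Q_s\to X$ parametrize the data $(x,E_1,E_{d+1},\gamma)$, where $E_1$ and $\gamma$ are as in Definition \ref{defZ}, the quotient $E_1/E_{d+1}$ has length $d$ and support in $U$, and $h(g\gamma|_D)\ne0$. Let $\cL_\chi$ be the Kummer sheaf of the quadratic character $\chi$, and let $\cK_s$ be the direct image with compact supports on $X$ of the complex
\[\cL_{V^\vee}(E_1/E_{d+1})\otimes\cL_\chi\big(h(g\gamma|_D)\big)\]
on $Q_s$. Over $\bar k$, a shift of this complex is a direct summand of the direct image of $\Ql$ under the proper map $Z_s\to Q_s$. Indeed, forgetting the $\eta_j$ yields $\bigotimes y_j^*Rf_*\Ql$, which has a shift of $\bigotimes y_j^*V^\vee$ as a summand. Forgetting $E_2,\dots,E_d$ turns the latter into the Springer complex of $V^\vee$. Forgetting $w$ contributes the factor $\Ql\oplus\cL_\chi$. Thus it suffices to find $s\in S^\circ(k)$, for some $k$, such that $V$ occurs in $\cK_s$.

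Put $\chi(0)=0$ and
\[\psi_h=\sum_{g'\in G(k)}\chi(h(g'))\,\delta_{g'}\in L^2(\cB).\]
The pair $(E_{d+1},g)$ equals $(\cO^n,g')$ in $\cB$ if and only if $g'=g\gamma|_D$ for some $\gamma$ as in (iii). Such a $\gamma$ is unique, because any two isomorphisms differ by a constant matrix. Hence $\psi_h(E_{d+1},g)=\sum_\gamma\chi(h(g\gamma|_D))$. The trace formula and Proposition \ref{proj} give for all $x\in X(k)$
\begin{equation}\label{trace}
t_{\cK_s}(x)=\big(T_x\Av^d_{V^\vee}\psi_h\big)(\cO^n,g)=c\cdot(\Pi\psi_h)(\cO^n,g)\cdot t_V(x).
\end{equation}

For fixed $g$ we have
\[(\Pi\psi_h)(\cO^n,g)=\sum_{g'}\chi(h(g'))\,(\Pi\delta_{g'})(\cO^n,g).\]
By Lemma \ref{support} the coefficient with $g'=g$ is non zero. By Lemma \ref{random} the sum is therefore non zero for at least one seventh of all $h\in\cP(k)$. On the other hand, $S^\circ$ is a dense open subset of an affine space, so $|S^\circ(k)|/|S(k)|$ tends to $1$ as $k$ grows. Moreover, among any $n$ consecutive powers of an invertible $n\times n$ matrix, one has non zero trace. So we can choose $k$ and $s\in S^\circ(k)$ with $t_V(\infty)\neq0$ and $(\Pi\psi_h)(\cO^n,g)\ne0$. By \eqref{trace} we get $t_{\cK_s}(\infty)\ne0$.

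We keep this $s$ and apply \eqref{trace} over all finite extensions of $k$. Over each of them $t_{\cK_s}$ is a constant multiple of $t_V$. Regarding the stalks at $\infty$ as geometrically constant complexes, we see that $\cK_s\otimes V_\infty$ and $V\otimes\cK_{s,\infty}$ have the same trace functions. By \cite[1.1.2]{Lau2} they have the same class in the Grothendieck group of $X$. The class of $\cK_{s,\infty}$ is non zero, since its trace is. The twists $V\otimes\alpha^{\deg}$ are irreducible and pairwise non isomorphic on every dense open subset. So one of them is generically a subquotient of a cohomology sheaf of $\cK_s\otimes V_\infty$. Hence $V$ occurs in $\cK_s$ over $\bar k$.
\end{proof}

\subsection{The complex case}

We return to the situation of Section \ref{setup}. It is essential that the definition of $Z$ does not involve the prime $p$.

\begin{prop}\label{complex}
There is a dense open subset of $S_\CC$ such that $V$ occurs in $Z_s$ for all its points $s$.
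\end{prop}

\begin{proof}
Choose a finitely generated ring $R\subset\CC$, smooth over $\ZZ[1/2\ell]$, over which $\infty$ and the points of $\PP^1\setminus U$ are pairwise disjoint sections and $Y\to U$ has a smooth projective model. We obtain a model $Z_R\to X_R\times_RS_R$. The sheaves of compactly supported cohomology of this morphism are constructible, and $S_R$ is integral of generic characteristic zero. So there are a non empty open subset $S^\circ\subset S_R$ and a divisor in $\PP^1\times S^\circ$, finite \'etale over $S^\circ$ and containing $(\PP^1\setminus U)\times S^\circ$, such that these sheaves are lisse on its complement $\Omega$.

Choose a closed point of $\operatorname{Spec}R$ in the image of $S^\circ$, with residue field $k_0$, and let $\Lambda$ be the ring of Witt vectors of $\bar k_0$. By smoothness, $R\to\bar k_0$ lifts to a map $R\to\Lambda$. We make it injective by sending \'etale coordinates to algebraically independent elements. Then we extend $R\subset\CC$ to an embedding $\Lambda\subset\CC$.

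Since $V$ occurs in $Y$, Lemma \ref{spec} (ii) shows that $V|_U$ is the restriction of an irreducible subquotient of some $R^if_*\Ql$ on $U_\Lambda$. By purity of the branch locus, this sheaf extends to a lisse sheaf on $(\PP^1\setminus D_0)_\Lambda$. Its restriction $\overline V$ to the special fibre is irreducible and tame, and it occurs in $Y_{\bar k_0}$.

By Proposition \ref{finite}, $\overline V$ occurs in $Z_{\bar s}$ for some $\bar s\in S^\circ(\bar k_0)$. As $S^\circ$ is smooth over $R$, we can lift $\bar s$ to $s\in S^\circ(\Lambda)$. By base change and Lemma \ref{spec} (ii), applied to $\Omega_s$, the local system $V$ occurs in the complex fibre of $Z_s$. By Lemma \ref{spec} (i) the same holds at every point of the connected variety $S^\circ\otimes_R\CC$.
\end{proof}

\subsection{Transversality}

From now on we work over $\CC$.

\begin{prop}\label{kleiman}
Let a connected algebraic group $G$ act transitively on a variety $\cM$. Let $A\to X$ be a smooth projective morphism to a smooth curve, let $\iota\colon A\to\cM$ and $B\to\cM$ be morphisms of varieties and let $x_0\in X$. Write $gA$ for $A$ equipped with the map $g\circ\iota$. Then for all $g$ in a dense open subset of $G$, every irreducible local system on $X$ which occurs in $gA\times_\cM B$ has good reduction at $x_0$.
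\end{prop}

\begin{proof}
For a variety $\beta\colon B\to\cM$ write $[B]=R\beta_!\CC$. We claim that $[B]$ lies in the triangulated category generated by finitely many $[B_1],\dots,[B_r]$, where each $B_j$ is smooth over $\CC$, connected and projective over $\cM$. To see this, choose a smooth affine dense open subset $B^\circ\subset B_{\rm red}$. By resolution of singularities, $B^\circ$ is a dense open subset of a smooth variety $B'$ which is projective over $\cM$. The cones of $[B^\circ]\to[B]$ and $[B^\circ]\to[B']$ are $[B\setminus B^\circ]$ and $[B'\setminus B^\circ]$. So the claim follows by induction on $\dim B$.

We apply Kleiman's theorem \cite[Theorem 2]{Kle} to the smooth varieties $A_{x_0}$ and $B_j$ over $\cM$. It states that for $g$ in a dense open subset of $G$, each $gA_{x_0}\times_\cM B_j$ is empty or smooth of codimension $\dim\cM$ in $A_{x_0}\times B_j$. Fix such a $g$ and put
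\[Y_j=gA\times_\cM B_j\longrightarrow X.\]
This morphism is projective. Locally, $Y_j$ is cut out by $\dim\cM$ equations in the smooth $X$-scheme $A\times B_j$. By the Jacobian criterion, $Y_j\to X$ is smooth along the fibre over $x_0$. By properness there is a Zariski neighbourhood $X'$ of $x_0$ over which all $Y_j$ are smooth.

Let $\Phi$ be the pullback along $g\circ\iota$, followed by the direct image along $A\to X$ and by restriction to $X'$. By base change, $\Phi[B_j]$ is the cohomology of the family $Y_j$, and $\Phi[B]$ is the compactly supported cohomology of the family $gA\times_\cM B$. Consider the complexes on $X'$ whose cohomology sheaves are local systems and all of whose irreducible subquotients occur in $\coprod Y_j$. They form a triangulated subcategory. It contains all $\Phi[B_j]$ and hence $\Phi[B]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We are in the situation of Section \ref{setup}. Put $E^\flat=\cO(-1)\oplus\cO^{n-1}$ and consider the pairs $(E,\tau)$ with $E\cong E^\flat$ and $\tau$ a level structure along $D$. The bundle $\End E^\flat$ is a sum of line bundles of degrees $-1$, $0$ and $1$. So $H^1(\End E^\flat)=0$, and every family of bundles isomorphic to $E^\flat$ is locally constant. Since $|D|\ge2$, we also have $H^0((\End E^\flat)(-D))=0$. So $\Aut(E^\flat)$ embeds into $\Aut(E^\flat|_D)$. Hence these pairs have the fine moduli space
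\[\cM=\Isom(E^\flat|_D,\cO_D^n)/\Aut(E^\flat),\]
on which $G$ acts transitively by $g\cdot(E,\tau)=(E,g\tau)$.

Let $A=X\times\PP^{n-1}$ be the variety of subsheaves $E_1\subset\cO^n$ with quotient of length one supported in $X$. Each such $E_1$ is isomorphic to $E^\flat$ and inherits the standard level structure of $\cO^n$. This defines $\iota\colon A\to\cM$. For $h\in\cP$ let $B_h\to\cM$ be the variety whose fibre over $(E_1,\tau)$ parametrizes chains $E_1\supset\dots\supset E_{d+1}$, points $\eta_j$ and isomorphisms $\gamma$ as in Definition \ref{defZ}, together with an element $w\ne0$ such that $w^2=h(\tau\circ\gamma|_D)$. Comparing the definitions, we find
\[Z_{(g,h)}=gA\times_\cM B_h\]
as varieties over $X$.

By Proposition \ref{complex} we can fix $h$ such that $V$ occurs in $Z_{(g,h)}$ for all $g$ in a dense open subset of $G$. This subset meets the one provided by Proposition \ref{kleiman} for $B=B_h$. Hence $V$ has good reduction at $x_0$.
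\end{proof}

\section{Translation to motives}

By a pure motive over a field $K$ of characteristic zero we mean an object of Andr\'e's category of motives for motivated cycles \cite{And}. This category is semisimple and Tannakian, and the $\ell$-adic realization $H$ is exact and faithful. Every object is a direct summand of a Tate twist $\hh(T)(j)$ of the motive of a smooth projective variety $T$.

\begin{defin}
Let $\Sigma$ be a finite set of discrete valuations of $K$ with residue characteristic different from $\ell$. A motive $M$ over $K$ is \textbf{unramified} along $\Sigma$ if the inertia groups at $\Sigma$ act trivially on $H(M)$. It has \textbf{good reduction} along $\Sigma$ if it is a direct summand of some $\hh(T)(j)$, where $T$ has a smooth projective model over the semilocal ring of $\Sigma$.
\end{defin}

Theorem \ref{main} only provides an embedding of local systems, which need not come from a map of motives. We repair this by a constant factor, which does not affect the reduction.

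\begin{thm}\label{NOS}
Let $K$ be a function field in one variable over a field $k$ of characteristic zero and let $\Sigma$ be a finite set of places of $K/k$. A pure motive $M$ over $K$ has good reduction along $\Sigma$ if and only if it is unramified along $\Sigma$. In this case, if $M$ is defined by an algebraic projector, the embedding of $M$ into $\hh(T)(j)$ can be given by an algebraic correspondence.
\end{thm}

\begin{proof}
A motive with good reduction is unramified by smooth and proper base change. For the converse, we may assume that $k$ is algebraically closed in $K$. All data are defined over a finitely generated subfield of $k$, and extension of constants does not change the inertia groups. So we may also assume that $\bar k\subset\CC$. Let $C$ be the smooth projective curve with function field $K$. Then $H(M)\otimes\Ql$ defines a local system $V$ of geometric origin on an open subset of $C_\CC$ containing $\Sigma_\CC$.

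By Theorem \ref{main}, $V$ embeds into the cohomology of a smooth projective family over a neighbourhood of $\Sigma_\CC$. We spread this family out over a smooth connected $\bar k$-variety, such that the complement of the neighbourhood becomes a finite \'etale divisor disjoint from $\Sigma$. By Lemma \ref{spec} (i) we may then specialize to a $\bar k$-point. The resulting family is defined over a finite extension $k'$ of $k$. We shrink its base to the preimage of a neighbourhood of $\Sigma$ in $C$ and compose with the \'etale map $C_{k'}\to C$. This yields a variety $T_1$ over $K$ with good reduction along $\Sigma$ and an injection
\begin{equation}\label{inj}
H(M)\otimes\Ql\hookrightarrow H(\hh(T_1))\otimes\Ql
\end{equation}
which is equivariant for the geometric Galois group $\Gamma=\operatorname{Gal}(\overline K/K\bar k)$.

The motive $M^\vee\otimes\hh(T_1)$ is a direct summand of some $\hh(T_2)(j)$. Spread $T_2$ out to a smooth projective family over an open subset of $C$, and let $T_3$ be a smooth projective compactification over $k$ of the total space. There is a natural $K$-morphism $T_2\to T_3\otimes_kK$. By the global invariant cycle theorem \cite[4.1.1]{De2}, the image of the induced map on cohomology is the space of $\Gamma$-invariants. Putting $M_0=\hh(T_3\otimes_kK)(j)$, we obtain a morphism
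\[M_0\longrightarrow M^\vee\otimes\hh(T_1)\]
whose realization has image $\Hom_\Gamma(H(M),H(\hh(T_1)))$. Consider its adjoint
\[M\longrightarrow\hh(T_1)\otimes M_0^\vee.\]
A vector in the kernel of its realization is killed by every $\Gamma$-equivariant map to $H(\hh(T_1))$. By \eqref{inj} it is zero. So the adjoint is a monomorphism, and it splits by semisimplicity.

The motive $M_0^\vee$ is defined over $k$. It is therefore a direct summand of a twist of the motive of a constant variety $T_4\otimes_kK$, and $T=T_1\times_kT_4$ has good reduction along $\Sigma$. Apart from the projector defining $M$, all correspondences used here are algebraic. This proves the last statement.
\end{proof}

\begin{cor}
Let $K$ be the function field of a normal variety of any dimension over a field of characteristic zero, and let $v$ be the valuation of a prime divisor. A pure motive over $K$ has good reduction at $v$ if and only if it is unramified at $v$.
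\end{cor}

\begin{proof}
Adjoin to the ground field lifts of a transcendence basis of the residue field of $v$. Over the resulting field, $K$ is a function field in one variable and $v$ is a place.
\end{proof}

\section{Degenerations with finite monodromy}

We apply the criterion to the whole motive of a degenerating variety. The first statement covers the degenerations without smooth filling mentioned in the introduction, whenever they are given over an algebraic curve.

\begin{cor}\label{degen}
Let $X$ be a smooth curve over a field of characteristic zero and let $Y\to U$ be a smooth projective family over a dense open subset. Assume that the local monodromy of its cohomology is trivial at all points of $X\setminus U$. Then there are an open subset $X'$ with $X=U\cup X'$, a smooth projective family $Y'\to X'$ and an algebraic correspondence over $U\cap X'$ which embeds the cohomology of each fibre $Y_x$ into a Tate twist of the cohomology of $Y'_x$.
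\end{cor}

\begin{proof}
Apply Theorem \ref{NOS} to the motive of the generic fibre and $\Sigma=X\setminus U$, and take the closure of the resulting cycle. It induces a morphism of lisse sheaves on $U\cap X'$ which is injective at the generic point, hence everywhere.
\end{proof}

We do not obtain the criterion over number fields in general. For the members of a fixed family, however, we get good reduction at almost all places, uniformly in the member.

\begin{cor}\label{arith}
In the situation of Corollary \ref{degen}, assume that $X$ is projective over a number field $k$. Then there is an integer $N_0$ with the following property. For every finite extension $k'$ of $k$ and every $x\in U(k')$, the motive $\hh(Y_x)$ has good reduction at each finite place of $k'$ not dividing $N_0$.
\end{cor}

\begin{proof}
For a suitable multiple $N_0$ of $\ell$, the curve $X$ has a projective model over $\cO_k[1/N_0]$ which is covered by models of $U$ and $X'$, and the families $Y$ and $Y'$ extend to smooth projective families over these. The point $x$ extends to the local ring of any place $v\nmid N_0$, and this extension factors through one of the two open sets. In the first case $Y_x$ has good reduction at $v$. In the second case $Y'_x$ has good reduction at $v$, and $\hh(Y_x)$ is a direct summand of a twist of $\hh(Y'_x)$.
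\end{proof}

\begin{ex}
Consider a Lefschetz pencil of even-dimensional varieties. By the Picard-Lefschetz formula, its local monodromies have order at most two. So Corollary \ref{degen} applies on a double cover of $\PP^1$ which is ramified at the critical values. If the pencil is defined over a number field, Corollary \ref{arith} shows that the motives of all its smooth members over number fields have potentially good reduction outside one fixed finite set of primes. This includes the remaining primes modulo which the member acquires a node.
\end{ex}

\appendix
\section{Appendix: Non vanishing of quadratic character sums}

The following application of the moment method was used in Proposition \ref{finite}.

\begin{lemma}\label{random}
Let $k=\FF_q$ with $q$ odd and let $\chi$ be its quadratic character, with $\chi(0)=0$. Let $(c_a)_{a\in k^r}$ be complex numbers, not all zero. Then
\[\sigma(h)=\sum_ac_a\chi(h(a))\]
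is non zero for at least one seventh of the polynomials $h\in k[z_1,\dots,z_r]$ of degree at most three.
\end{lemma}

\begin{proof}
Given at most four distinct points, a product of at most three affine linear forms vanishes at all of them except a prescribed one. So for uniformly distributed $h$, any four of the random variables $\chi(h(a))$ are independent. Their odd moments vanish, and their second and fourth moments equal $1-1/q$. With $C=\sum|c_a|^2$, the expectations satisfy
\[\mathbb E|\sigma|^2=(1-1/q)\,C,\qquad\mathbb E|\sigma|^4\le3C^2.\]
By the Cauchy-Schwarz inequality, the probability that $\sigma\ne0$ is at least
\[\frac{(\mathbb E|\sigma|^2)^2}{\mathbb E|\sigma|^4}\ge\frac{(1-1/q)^2}{3}\ge\frac4{27}>\frac17.\qedhere\]
\end{proof}

\begin{thebibliography}{ABPS16}

\bibitem[ABPS16]{ABPS}
Anne-Marie Aubert, Paul Baum, Roger Plymen, and Maarten Solleveld, \emph{Depth and the local Langlands correspondence}, Arbeitstagung Bonn 2013, Progr. Math., vol. 319, Birkh\"auser, 2016, pp.~17--41.

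\bibitem[And96]{And}
Yves Andr\'e, \emph{Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IHES \textbf{83} (1996), 5--49.

\bibitem[CvS18]{CvS}
S{\l}awomir Cynk and Duco van Straten, \emph{A special Calabi-Yau degeneration with trivial monodromy}, 2018, arXiv:1812.01622.

\bibitem[Del68]{De1}
Pierre Deligne, \emph{Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IHES \textbf{35} (1968), 107--126.

\bibitem[Del71]{De2}
Pierre Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IHES \textbf{40} (1971), 5--57.

\bibitem[Del80]{De3}
Pierre Deligne, \emph{La conjecture de Weil II}, Publ. Math. IHES \textbf{52} (1980), 137--252.

\bibitem[F{\ae}r24]{Fae}
Joakim F{\ae}rgeman, \emph{Motivic realization of rigid $G$-local systems on curves and tamely ramified geometric Langlands}, 2024, arXiv:2405.18268.

\bibitem[FGV02]{FGV}
Edward Frenkel, Dennis Gaitsgory, and Kari Vilonen, \emph{On the geometric Langlands conjecture}, J. Amer. Math. Soc. \textbf{15} (2002), 367--417.

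\bibitem[Fri83]{Fri}
Robert Friedman, \emph{A degenerating family of quintic surfaces with trivial monodromy}, Duke Math. J. \textbf{50} (1983), 203--214.

\bibitem[Har74]{Har}
G\"unter Harder, \emph{Chevalley groups over function fields and automorphic forms}, Ann. of Math. \textbf{100} (1974), 249--306.

\bibitem[HNY13]{HNY}
Jochen Heinloth, Bao Ch\^au Ng\^o, and Zhiwei Yun, \emph{Kloosterman sheaves for reductive groups}, Ann. of Math. \textbf{177} (2013), 241--310.

\bibitem[Kle74]{Kle}
Steven L. Kleiman, \emph{The transversality of a general translate}, Compositio Math. \textbf{28} (1974), 287--297.

\bibitem[KLSV18]{KLSV}
J\'anos Koll\'ar, Radu Laza, Giulia Sacc\`a, and Claire Voisin, \emph{Remarks on degenerations of hyper-K\"ahler manifolds}, Ann. Inst. Fourier \textbf{68} (2018), 2837--2882.

\bibitem[Kul77]{Kul}
Viktor S. Kulikov, \emph{Degenerations of K3 surfaces and Enriques surfaces}, Math. USSR Izv. \textbf{11} (1977), 957--989.

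\bibitem[Laf02]{Laf}
Laurent Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. \textbf{147} (2002), 1--241.

\bibitem[Lau87a]{Lau1}
G\'erard Laumon, \emph{Correspondance de Langlands g\'eom\'etrique pour les corps de fonctions}, Duke Math. J. \textbf{54} (1987), 309--359.

\bibitem[Lau87b]{Lau2}
G\'erard Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IHES \textbf{65} (1987), 131--210.

\bibitem[LS18]{LS}
Adrian Langer and Carlos Simpson, \emph{Rank 3 rigid representations of projective fundamental groups}, Compositio Math. \textbf{154} (2018), 1534--1570.

\bibitem[MO]{MO}
\emph{Motivic generalisation of N\'eron-Ogg-Shafarevich criterion}, MathOverflow, question 108953.

\bibitem[MW95]{MW}
Colette M{\oe}glin and Jean-Loup Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Tracts in Mathematics, vol. 113, Cambridge University Press, 1995.

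\bibitem[PP81]{PP}
Ulf Persson and Henry Pinkham, \emph{Degeneration of surfaces with trivial canonical bundle}, Ann. of Math. \textbf{113} (1981), 45--66.

\bibitem[SGA1]{SGA1}
Alexander Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Mathematics, vol. 224, Springer-Verlag, 1971.

\bibitem[ST68]{ST}
Jean-Pierre Serre and John Tate, \emph{Good reduction of abelian varieties}, Ann. of Math. \textbf{88} (1968), 492--517.

\bibitem[Voi90]{Voi}
Claire Voisin, \emph{D\'eg\'en\'erations de Lefschetz et variations de structures de Hodge}, J. Differential Geom. \textbf{31} (1990), 527--534.

\end{thebibliography}
\end{document}
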